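\documentclass{amsart}
\usepackage[body={6in,9in}]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Jac}{\mathrm{Jac}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Qtwo}{\overline{\QQ}_2}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Iterated two-cover descent on hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

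\begin{abstract}
We prove a uniform boundedness theorem for descent on hyperelliptic curves. Let
$C$ be such a curve, of genus $g\geq 2$ over a number field of degree $d$, and let
$W$ be a rational Weierstrass point. After an explicit number of two-cover
descents, depending only on $g$ and $d$, the cover to which $W$ lifts has no
rational points apart from those above $W$. There is no hypothesis on the
Mordell-Weil rank, the height or the reduction of $C$. The only Diophantine input
is Fermat's theorem on $a^4-b^4=c^2$. We also show that four descents suffice for
curves over $\QQ$ with five rational Weierstrass points, and we give an
application to double covers of curves of genus $1$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the problem of determining the rational points on a
curve $C$ of genus $g\geq 2$ over a number field $k$, and with how much of that
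problem descent can do unaided. All curves are smooth, projective and
geometrically connected.

A \emph{two-cover} of $C$ is an unramified cover that is geometrically the
pull-back of $C$ under multiplication by $2$ on $\Jac(C)$. Each rational point of
$C$ lifts to exactly one two-cover, and only finitely many two-covers have points
everywhere locally. For hyperelliptic curves, Bruin and Stoll \cite{BS} give a
practical way of finding these. If there are none, then $C(k)$ is empty. If there
are some, the construction can be applied to each of them again.

When $C$ has an obvious rational point, this process cannot end with the empty set.
The basic case is a curve $y^2=f(x)$ with $f$ of odd degree, which has a rational
Weierstrass point $W$ at infinity. After $m$ steps we are left with, at the very
least, the cover $C_m$ to which $W$ lifts. No local condition rules out this cover,
and other rational points of $C$ might lift to it as well. One therefore proceeds
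as follows.
\begin{enumerate}
\item Determine the covers that have points everywhere locally.
\item Show that the covers without a known rational point have none.
\item Show that the remaining covers have no rational points besides the known ones.
\end{enumerate}
The first step is effective, and Stoll conjectures that the second can always be
done by further descent \cite{StollDescent}. The third asks for all rational points
on a curve of large genus. It is usually attempted by a variant of Chabauty's
method, as in \cite[Section~8]{BS}, which requires some Mordell-Weil rank to be
small. The variant in \cite{PS,StollChabauty} requires instead that a Selmer group
is in favourable position at the prime $2$.

In the present article we show that, for the cover belonging to a Weierstrass point,
the third step can be omitted once a fixed number of descents have been done.

\begin{theorem}\label{thm:main}
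Let $C$ be a hyperelliptic curve of genus $g\geq 2$ over a number field $k$ of
degree at most $d$, and let $W\in C(k)$ be a Weierstrass point. If
$$m\geq 64\,dg^4\bigl(\log_2(dg^4)+18\bigr),$$
then every $k$-rational point of $C_m$ lies above $W$.
\end{theorem}

For a single curve, the existence of some such $m$ follows from Faltings' theorem
and Mochizuki's injectivity theorem for pro-$p$ sections
\cite[Theorem~C]{Mochizuki}. What is new is that $m$ is explicit and does not
depend on the curve. Theorem~\ref{thm:main} determines the rational points on every
member of a family of curves with $2g-1$ moduli, over all number fields of degree
at most $d$ at once.

The uniform bounds for the number of rational points in \cite{DGH,Kuhne} involve the
Mordell-Weil rank, and the bounds in \cite{CHM}, which do not, rest on Lang's
conjectures. Kim's extension of Chabauty's method is now known to give finiteness
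over $\QQ$ \cite{Zehavi}, at a depth that is allowed to depend on the curve. The
closest relatives of Theorem~\ref{thm:main} are the theorems of Manin, Kamienny and
Merel \cite{Manin,Kamienny,Merel} on points of bounded degree on modular curves (see
\cite{Yap} for a recent approach), and the work of Cadoret and Tamagawa \cite{CT} on
$\ell$-adic towers. Those results concern covers of one fixed curve.

Our proof combines two known ideas. The first is that of Bogomolov and Tschinkel
\cite{BT}, extended by Poonen \cite{Poonen} and applied to rational points in
\cite{EH}: every hyperelliptic curve has an unramified cover that maps onto one fixed
curve. We need a version in which $W$ is sent to one fixed \emph{point}. After setting
up notation in Section~\ref{sec:definition}, we obtain such a map in
Section~\ref{sec:fermat}, with the Fermat quartic as target. It is built from the
functions that Siegel \cite{Siegel} used to study integral points.

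The second idea is Kamienny's. If all conjugates of an algebraic point are
$p$-adically close to the base point, then its trace to a quotient of rank $0$ gives
relations between power sums. We need arbitrarily many such relations. In
Section~\ref{sec:maps} we find them by means of unramified correspondences from the
Fermat quartic to itself. As in Manin's argument, these give many maps to a single
elliptic curve. Section~\ref{sec:local} contains the $2$-adic estimates, and
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

In Section~\ref{sec:split} we show that $m=4$ suffices, in every genus, when $k=\QQ$
and $C$ has five rational Weierstrass points. Section~\ref{sec:genus1} treats double
covers of curves of genus $1$. In Section~\ref{sec:efficiency} we show that
$O(\log dg)$ descents already give a uniform bound on the number of rational points.

We do not settle whether the solvability of a curve is decidable, nor the density
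question in \cite[Section~10]{BS}. Both concern the second step above, whereas our
results concern the third.

\section{Definition of the iterated two-covers}\label{sec:definition}

Let $k$ be a field of characteristic $0$ and let $X$ be a curve or an abelian
variety over $k$, with a marked point $P\in X(k)$. On an abelian variety we mark the
origin. A morphism is \emph{pointed} if it respects the marked points. We put
$\Pi_0=\pi_1(X_{\kbar},P)$ and write $\Pi_{m+1}$ for the closed subgroup generated by
the squares in $\Pi_m$. The point $P$ identifies $\pi_1(X,P)$ with
$\Pi_0\rtimes\Gal(\kbar/k)$.

\begin{definition}
The \emph{$m$-fold two-cover of $X$ through $P$} is the unramified cover
$\pr:X_m\to X$ corresponding to $\Pi_m\rtimes\Gal(\kbar/k)$. It comes with a marked
point $P_m\in X_m(k)$ above $P$. For an extension $L/k$, we say that $Q\in X(L)$ has
\emph{depth at least $m$} over $L$ if it is the image of a point of $X_m(L)$.
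\end{definition}

If $X$ is a curve, then $X_{m+1}$ is the two-cover of $X_m$ to which $P_m$ lifts. In
general $(X_a)_b=X_{a+b}$. If $X$ is an abelian variety, then $X_m\to X$ is
multiplication by $2^m$.

\begin{lemma}\label{lem:basic}\strut
\begin{enumerate}
\item[(a)] A pointed morphism $X\to X'$ over $k$ lifts to a pointed morphism
$X_m\to X'_m$ over $k$. In particular, it does not decrease depth.
\item[(b)] If $X$ is a curve and the divisor of $\varphi\in\kbar(X_m)^*$ is divisible
by $2$, then $\varphi$ is a square in $\kbar(X_{m+1})$. If moreover $\varphi$ is
defined over $k$ and $\varphi(P_m)=c^2$ with $c\in k^*$, then the square root with
value $c$ at $P_{m+1}$ is defined over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The induced homomorphism of fundamental groups maps $\Pi_m$ into $\Pi'_m$, so a
pointed lift exists over $\kbar$. It is unique and therefore defined over $k$. In
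(b), adjoining $\sqrt{\varphi}$ gives an unramified cover of $X_m$ of degree at most
$2$, and $X_{m+1}$ dominates every such cover over $\kbar$. The normalized square root
is again unique.
\end{proof}

For a curve $C$ over a number field $k$, we write $\Sel_m(C/k)$ for the set of
isomorphism classes of covers of $C$ that correspond to $\Pi_m$ over $\kbar$ and have
points everywhere locally. This set is finite and computable, and every point of
$C(k)$ lifts to a rational point on exactly one of its members; see
\cite[Section~5]{StollDescent}. For $m=1$ it is the $2$-Selmer set of \cite{BS}.

\section{Mapping to the Fermat quartic}\label{sec:fermat}

We use the model
$$F:\ r^4-q^4=1,\qquad O=(q,r)=(0,1)$$
of the Fermat quartic over $\QQ$, with $O$ as its marked point.

\begin{definition}
Let $C$ be a curve over $k$ with marked point $W$. We call a non-constant function
$\tau$ on $C_1$ \emph{admissible} if $\tau(W_1)=0$ and the divisors of $\tau$ and of
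$1+\tau$ are divisible by $4$ and supported above $W$.
\end{definition}

\begin{lemma}\label{lem:phi}
Suppose that $C_1$ has an admissible function $\tau$ defined over an extension $K$ of
$k$. Then there are an extension $L/K$ of degree at most $4$ and a pointed morphism
$\phi:C_3\to F$ over $L$ with $q^4\circ\phi=\tau$. All points of $\phi^{-1}(O)$ lie
above $W$.
\end{lemma}

\begin{proof}
Two applications of Lemma~\ref{lem:basic}(b) show that $\tau$ and $1+\tau$ have fourth
roots $q$ and $r$ on $C_3$. We normalize $r$ by $r(W_3)=1$, so that it is defined over
$K$. The Galois group of $K$ permutes the four choices for $q$, so any one of them is
defined over an extension of degree at most $4$. We take $\phi=(q,r)$.
\end{proof}

Now let $C$ be hyperelliptic of genus $g\geq2$ and let $W\in C(k)$ be a Weierstrass
point. We choose a model $y^2=f(x)$ with $\deg f=2g+1$ and $W$ at infinity. Let
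$\theta_1,\ldots,\theta_4$ be four distinct roots of $f$.

\begin{prop}\label{prop:tau}
The curve $C_1$ has an admissible function defined over
$K=k(\theta_1,\ldots,\theta_4)$.
\end{prop}

\begin{proof}
The divisor of $x-\theta_i$ is $2(\theta_i,0)-2W$, so $x-\theta_i=u_i^2$ for some
$u_i\in\kbar(C_1)$. The function $u_i$ has simple poles above $W$ and no other poles.
At a point above $W$ the quotient $u_i/u_1$ takes a value $\epsilon_i=\pm1$. We choose
the signs of the $u_i$ so that all $\epsilon_i$ equal $1$ at $W_1$. The quotients
$u_i/u_1$ are then defined over $K$, and hence so is the function $\tau$ given by
$$\tau=\frac{(u_1-u_2)(u_4-u_3)}{(u_1+u_4)(u_2+u_3)},\qquad
1+\tau=\frac{(u_1+u_3)(u_2+u_4)}{(u_1+u_4)(u_2+u_3)}.$$
For $i\neq j$, the product $(u_i-u_j)(u_i+u_j)=\theta_j-\theta_i$ is a non-zero
constant. Hence $u_i\pm u_j$ has no zeros or poles away from $W$. At a point above $W$,
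one of the two factors has a simple pole and the other must have a simple zero. More
precisely, $\ord(u_i\pm u_j)=\mp\epsilon_i\epsilon_j$. It follows that
$$\ord(\tau)=(\epsilon_1+\epsilon_3)(\epsilon_2+\epsilon_4),\qquad
\ord(1+\tau)=(\epsilon_1-\epsilon_2)(\epsilon_4-\epsilon_3).$$
Both orders are divisible by $4$, and $\tau$ has a zero of order $4$ at $W_1$.
\end{proof}

The pointed curve $(F,O)$ does not depend on $f$. From here on, $f$ enters only through
the field $L$, whose degree is bounded.

\section{Correspondences on the Fermat quartic}\label{sec:maps}

We consider the elliptic curve and the function
$$E:\ y^2=x^3+4x,\qquad h=\frac{x^2-4}{x^2+4}.$$
The group $E(\QQ)$ is finite; this is a form of Fermat's theorem that $a^4-b^4=c^2$ has
no solution in non-zero integers. The divisor of $h$ is supported on $E[4]$, and $h$ takes
the value $1$ at the origin. There are two pointed morphisms $F\to E$ over $\QQ$, given by
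$$\pi_1(q,r)=\Bigl(\frac{2(r+1)}{r-1},\frac{4q^2}{(r-1)^2}\Bigr),\qquad
\pi_2(q,r)=\Bigl(\frac{2(r^2+1)}{q^2},\frac{4r(r^2+1)}{q^3}\Bigr).$$
With $\omega=-dx/y$, a direct computation gives
\begin{equation}\label{eq:pullbacks}
h\circ\pi_1=\frac{2r}{r^2+1},\qquad h\circ\pi_2=\frac1{r^2},\qquad
\pi_1^*\omega=\frac{q\,dq}{r^3},\qquad \pi_2^*\omega=\frac{dq}{r^3}.
\end{equation}
The map $\pi_1$ is the quotient by $q\mapsto -q$ and is branched over $E[2]$. The map
$\pi_2$ is the double cover obtained by adjoining $\sqrt h$, since $r=1/\sqrt h$ and
$q=2rx/y$.

\begin{lemma}\label{lem:corr}
Let $L$ be a number field, let $1\leq j<n$ and suppose that $Q\in F(L)$ has depth at least
$n$. Then there is a point $Q'\in F(L)$ of depth at least $n-j-1$ such that
$$2^j\pi_2(Q')=\pi_1(Q).$$
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(a) there is a pointed morphism $\rho:F_j\to E$ over $\QQ$ with
$[2^j]\circ\rho=\pi_1\circ\pr$. Suppose that $\rho(Z)\in E[4]$. Since $j\geq1$, we have
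$\pi_1(\pr(Z))\in E[2]$, so $\pi_1$ is ramified at $\pr(Z)$. As $\pr$ and $[2^j]$ are
unramified, $\rho$ has ramification index $2$ at $Z$.

Therefore the divisor of $h\circ\rho$ is divisible by $2$. By Lemma~\ref{lem:basic}(b),
this function has a square root on $F_{j+1}$, defined over $\QQ$ and with value $1$ at the
marked point. We obtain a pointed morphism $\psi:F_{j+1}\to F$ over $\QQ$ with
$[2^j]\circ\pi_2\circ\psi=\pi_1\circ\pr$.

Choose a point of $F_n(L)$ above $Q$. Its image in $F_{j+1}(L)$ has depth at least
$n-j-1$, and we let $Q'$ be the image of that point under $\psi$.
\end{proof}

\section{Computations at the places above $2$}\label{sec:local}

In this section, $v$ is the valuation on $\Qtwo$ with $v(2)=1$. We fix an integer
$D\geq1$ and put
$$n_0=6+\lceil\log_2D\rceil.$$

We first parametrize a neighbourhood of $O$. A \emph{Hurwitz series} is a power series
$\sum a_iu^i/i!$ with $a_i\in\ZZ$. These form a ring that is closed under integration and
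under substitution of Hurwitz series without constant term. The compositional inverse of a
Hurwitz series $u+\cdots$ is again a Hurwitz series. Since $v(i!)\leq i-1$ for $i\geq1$,
they all converge for $v(u)>1$. We define Hurwitz series $q(u)$, $r(u)$ and $\Lambda(u)$ by
\begin{equation}\label{eq:ode}
q'=r^3,\quad r'=q^3,\quad \Lambda'=q,\qquad q(0)=\Lambda(0)=0,\quad r(0)=1.
\end{equation}
Then $r(u)^4-q(u)^4=1$, and for $v(u)>1$ we have
\begin{equation}\label{eq:valuations}
v(q(u))=v(u),\qquad v(r(u)-1)>1,\qquad v(\Lambda(u))=2v(u)-1.
\end{equation}
A fourth root of unity $\zeta\neq1$ has $v(\zeta-1)\leq1$. Hence $u\mapsto(q(u),r(u))$ is a
bijection from the disc $v(u)>1$ onto
$$U=\{(q,r)\in F(\Qtwo): v(q)>1,\ v(r-1)>1\}.$$
We write $u(Q)$ for the parameter of $Q\in U$.

Let $\Log:E(\Qtwo)\to\Qtwo$ be the logarithm with differential $\omega$. It is a
homomorphism, so it vanishes on torsion points. Both $\pi_1$ and $\pi_2$ map $U$ into the
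region $v(x)<0$, where $\Log$ is given by the logarithm of the formal group. Integrating
\eqref{eq:pullbacks} therefore gives
\begin{equation}\label{eq:logs}
\Log\pi_1(Q)=\Lambda(u(Q)),\qquad \Log\pi_2(Q)=u(Q)\qquad\text{for }Q\in U.
\end{equation}

\begin{lemma}\label{lem:close}
Let $L\subset\Qtwo$ have degree at most $D$ over $\QQ_2$, and suppose that $Q\in F(L)$ has
depth at least $n$, where $n>n_0$. Then $Q\in U$ and $v(u(Q))\geq n-n_0+1$.
\end{lemma}

\begin{proof}
We claim that every $R\in2^nE(L)$ satisfies one of
\begin{enumerate}
\item[(i)] $v(h(R))=\frac12$,
\item[(ii)] $v(x(R))\leq-2(n-n_0)$, and consequently $v(h(R)-1)\geq7$,
\end{enumerate}
where the origin is counted under (ii).

Since $j(E)=1728$, the curve $E$ has good reduction over $L'=L(E[3])$ by
\cite[Section~2]{ST}. The reduction is supersingular, so its group of points over the
residue field has odd order. Our equation for $E$ has discriminant $-2^{12}$. Hence a
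minimal equation over $L'$ has coordinates $x',y'$ with $x=\lambda^2x'+\kappa$, where
$v(\lambda)=1$ and $v(\kappa)\geq0$; see \cite[Proposition~VII.1.3]{Silverman}.

Suppose that $R$ has non-zero reduction. So has a point of order $3$, with first coordinate
$x_0$ say. Then $x'$ is integral at both points, so $v(x(R)-x_0)\geq2$. The $3$-division
equation reads $3(x_0^2+4)^2=64$, which gives
$$v(x_0)=1,\qquad v(x_0^2+4)=3,\qquad v(x_0^2-4)=\tfrac72.$$
As $v(x(R)^2-x_0^2)\geq4$, we find that (i) holds.

Suppose that $R=2^nR'$ has zero reduction. Then so has $R'$. Since $[L':\QQ_2]\leq48D$, the
parameter $z=-x'/y'$ satisfies $v(z(R'))\geq2^{-n_0}$. Doubling a point in the formal group
replaces $v(z)$ by at least $\min(2v(z),v(z)+1)$. Hence $v(z(R))\geq n-n_0+1$, and
$v(x(R))=2-2v(z(R))$ gives (ii). This proves the claim.

By Lemma~\ref{lem:basic}(a), the claim applies to $\pi_1(Q)$ and to $\pi_2(Q)$. In
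particular $h(\pi_2(Q))\neq0$, so $Q=(q,r)$ is an affine point. If $\pi_2(Q)$ satisfies (i),
then \eqref{eq:pullbacks} gives $v(r)=-\frac14$ and $v(h(\pi_1(Q)))=\frac54$, which is
impossible. So $\pi_2(Q)$ satisfies (ii), and $v(r^2-1)\geq7$. Then $v(r^2+1)=1$ and
$v(h(\pi_1(Q)))=0$, so $\pi_1(Q)$ satisfies (ii) as well. From
$$x(\pi_1(Q))=2+\frac4{r-1},\qquad x(\pi_2(Q))=\frac{2(r^2+1)}{q^2}$$
we now read off that $v(r-1)>2$ and $v(q)\geq n-n_0+1$.
\end{proof}

Only exponents congruent to $2$ modulo $4$ occur in $\Lambda$, and the corresponding power
sums can all vanish without the variables being zero. We repair this by composing $\Lambda$
with itself.

\begin{lemma}\label{lem:G}
The series $G(u)=\Lambda\bigl(\tfrac12\Lambda(2u)\bigr)$ has the form
$\sum_{i\geq1}c_iu^{4i}$, where all $c_i$ are non-zero and
$$-4i\leq v(c_i)\leq4i\log_2(16i).$$
\end{lemma}

\begin{proof}
By induction from \eqref{eq:ode}, the coefficients of $q$ and $r$ are non-negative, and they
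are positive exactly for the exponents congruent to $1$ and to $0$ modulo $4$, respectively.
So $\Lambda$ is $u^2$ times a series in $u^4$ with positive coefficients. It follows that $G$
is a series in $u^4$. Every $c_i$ is positive, because this is already true of the
contribution $\frac12(\frac12\Lambda(2u))^2$. Since $\frac12\Lambda(2u)$ is a Hurwitz series,
so is $G$. Thus $(4i)!\,c_i$ is a positive integer, which gives the lower bound.

For the upper bound we work over the reals. The solution of $q'=(1+q^4)^{3/4}$, $q(0)=0$ has
$q'<2$ as long as $q\leq1$. So it is analytic and at most $1$ on $[0,\frac12]$. Its Taylor
coefficients are non-negative, so by Pringsheim's theorem its Taylor series converges on this
interval. Hence $\Lambda(\frac12)\leq\frac12$ and $G(\frac14)\leq\Lambda(\frac14)<1$. We obtain
$c_i\leq4^{4i}$, so the positive integer $(4i)!\,c_i$ is at most $(16i)^{4i}$.
\end{proof}

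\begin{lemma}\label{lem:zero}
Let $w_1,\ldots,w_D\in\Qtwo$ have valuation at least $D(\log_2D+7)$, and suppose that
$$G(2^aw_1)+\cdots+G(2^aw_D)=0\qquad\text{for }a=0,\ldots,D-1.$$
Then $w_1=\cdots=w_D=0$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mu$ be the least of the valuations, and suppose that it is attained $s$
times. We write $p_i$ and $e_i$ for the power sums and the elementary symmetric functions of
$w_1^4,\ldots,w_D^4$. Both have valuation at least $4i\mu$, and $v(e_s)=4s\mu$. Newton's
identity $se_s=\sum_{i=1}^s(-1)^{i-1}e_{s-i}p_i$ shows that there is an index $1\leq b\leq D$
with
$$v(p_b)\leq4b\mu+\log_2D.$$
The hypothesis says that $\sum_ic_ip_i16^{ai}=0$ for $0\leq a<D$. Hence
$\sum_ic_ip_iH(16^i)=0$ for every polynomial $H$ of degree less than $D$. We take
$$H(X)=\prod_{1\leq l\leq D,\ l\neq b}(X-16^l),\qquad\text{so that}\qquad
c_bp_bH(16^b)=-\sum_{i>D}c_ip_iH(16^i).$$
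For $i>D$ we have $v(H(16^i))=\sum_l4l\geq\sum_l4\min(l,b)=v(H(16^b))$. With
Lemma~\ref{lem:G} it follows that
$$4(D+1)(\mu-1)\leq v(c_bp_b)\leq4D\log_2(16D)+4D\mu+\log_2D.$$
Therefore
$$4\mu\leq4D\log_2D+20D+4+\log_2D<4D(\log_2D+7),$$
contrary to our assumption.
\end{proof}

\section{Proving non-existence of further rational points}\label{sec:proof}

We can now treat the Fermat quartic over all number fields of bounded degree.

\begin{theorem}\label{thm:fermat}
Let $L$ be a number field of degree at most $D$ and let $n\geq D(\log_2D+11)$. Then $O$ is the
only point of $F(L)$ of depth at least $n$.
\end{theorem}

\begin{proof}
Since $n_0\leq D+5\leq6D$, we have
\begin{equation}\label{eq:room}
n-n_0\geq D(\log_2D+5)\geq D+4.
\end{equation}
Let $Q\in F(L)$ have depth at least $n$. For each $j=1,\ldots,D$ we apply Lemma~\ref{lem:corr}
twice and obtain points $Q_j',Q_j''\in F(L)$ with
$$2^j\pi_2(Q_j')=\pi_1(Q),\qquad 2\pi_2(Q_j'')=\pi_1(Q_j').$$
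All these points have depth at least $n-D-3$, which exceeds $n_0$ by \eqref{eq:room}. By
Lemma~\ref{lem:close}, their images under any embedding $\sigma:L\to\Qtwo$ lie in $U$. We put
$z_\sigma=\Lambda(u(\sigma Q))$. Then \eqref{eq:logs} gives in turn
$$u(\sigma Q_j')=\frac{z_\sigma}{2^j},\qquad
u(\sigma Q_j'')=\frac12\Lambda\Bigl(\frac{z_\sigma}{2^j}\Bigr),\qquad
\Log\pi_1(\sigma Q_j'')=G\Bigl(\frac{z_\sigma}{2^{j+1}}\Bigr).$$
The point $\sum_\sigma\pi_1(\sigma Q_j'')$ lies in the finite group $E(\QQ)$, so its logarithm
is zero. With $w_\sigma=z_\sigma/2^{D+1}$, this says that
$$\sum_\sigma G(2^{D-j}w_\sigma)=0\qquad\text{for }j=1,\ldots,D.$$
By Lemma~\ref{lem:close}, \eqref{eq:valuations} and \eqref{eq:room}, we have
$$v(w_\sigma)\geq2(n-n_0)-D\geq D(\log_2D+7).$$
We apply Lemma~\ref{lem:zero}, after adding zeros to the list if $[L:\QQ]<D$. It shows that
every $w_\sigma$ is zero. By \eqref{eq:valuations} this means $u(\sigma Q)=0$, so $Q=O$.
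\end{proof}

\begin{cor}\label{cor:admissible}
Let $C$ be a curve over a number field $k$ with marked point $W$. Suppose that $C_1$ has an
admissible function defined over a field $K\supset k$, and let $D\geq4[K:\QQ]$ be an integer.
If $m\geq D(\log_2D+12)$, then every point of $C_m(k)$ lies above $W$.
\end{cor}

\begin{proof}
Let $L$ and $\phi$ be as in Lemma~\ref{lem:phi}, so that $[L:\QQ]\leq D$. The image in $C_3(k)$
of a point of $C_m(k)$ has depth at least $m-3\geq D(\log_2D+11)$. By Lemma~\ref{lem:basic}(a),
so has its image under $\phi$. That image is $O$ by Theorem~\ref{thm:fermat}, so the point lies
above $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $K$ of Proposition~\ref{prop:tau} has degree at most
$$d(2g+1)(2g)(2g-1)(2g-2)\leq16dg^4.$$
We apply Corollary~\ref{cor:admissible} with $D=64dg^4$.
\end{proof}

In terms of Selmer sets, the result reads as follows.

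\begin{cor}\label{cor:selmer}
Let $C$ be a hyperelliptic curve over $k$, and let $g$, $d$ and $m$ be as in
Theorem~\ref{thm:main}. Let $S\subset\Sel_m(C/k)$ consist of the covers to which no rational
Weierstrass point lifts. Then the non-Weierstrass points of $C(k)$ are exactly the images of
the rational points on the members of $S$. In particular, if $S$ is empty, then $C(k)$ consists
of Weierstrass points.
\end{cor}

\begin{proof}
Every point of $C(k)$ lifts to exactly one member of $\Sel_m(C/k)$. By Theorem~\ref{thm:main},
the member to which a Weierstrass point lifts accounts for no other point.
\end{proof}

So, to show that $C$ has only the trivial rational points, it suffices to show that finitely
many computable curves have none at all. This is the kind of statement that descent can prove.

\begin{remark}\label{rem:degree}
The field $k$ in Theorem~\ref{thm:main} may be enlarged, so the theorem says something about
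every hyperelliptic curve over $\overline{\QQ}$ and each of its Weierstrass points. If $C$, $W$
and a point of $C_m$ not above $W$ are all defined over a field of degree $d$, then
$64dg^4(\log_2(dg^4)+18)>m$. Note also that the genus enters only through the degree of the
field of definition of five Weierstrass points.
\end{remark}

\section{Applications to curves with five rational Weierstrass points}\label{sec:split}

The bound in Theorem~\ref{thm:main} is presumably far from the truth. However, one descent is
not enough.

\begin{example}
Let $a_1,\ldots,a_{2g+1}$ be distinct positive rational numbers and consider
$$C:\ y^2=(x+a_1^2)\cdots(x+a_{2g+1}^2).$$
At the point $P=(0,a_1\cdots a_{2g+1})$ every factor is a square. Hence $P$ has the same image
as $W$ under the descent map of \cite{BS}, and it lifts to $C_1(\QQ)$. These curves are Zariski
dense in the moduli space of hyperelliptic curves.
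\end{example}

For curves such as these we can do much better than Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:four}
Let $C$ be a hyperelliptic curve over $\QQ$, of any genus $g\geq2$, with at least five rational
Weierstrass points, and let $W$ be one of them. Then every rational point of $C_4$ lies above
$W$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:tau}, we have an admissible $\tau\in\QQ(C_1)$, whose zeros and poles
all have order $4$. We apply Lemma~\ref{lem:basic}(b) repeatedly. Let $\beta\in\QQ(C_2)$ be the
square root of $1+\tau$ with $\beta(W_2)=1$. Its divisor is divisible by $2$. Since
$(\beta+1)(\beta-1)=\tau$, the function $1+\beta$ has zeros of order $4$ and poles of order $2$.
So there are $r,\gamma\in\QQ(C_3)$ with
$$r^2=\beta,\quad r(W_3)=1,\qquad \gamma^2=2(1+\beta),\quad\gamma(W_3)=2.$$
Both $\gamma$ and $1+r$ have simple poles at the poles of $\tau$ and no other poles. Their zeros
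have order $2$ and $4$, respectively. Hence $\gamma/(1+r)$, which has value $1$ at $W_3$, has a
square root $s\in\QQ(C_4)$. We have
$$s^4=\frac{2(1+r^2)}{(1+r)^2}=1+\Bigl(\frac{r-1}{r+1}\Bigr)^2.$$
At a rational point not above $W$, the value of $\tau=r^4-1$ is finite and non-zero. So $s^4-1$
would be the square of a non-zero rational number, contradicting Fermat's theorem.
\end{proof}

\section{Applications to double covers of genus $1$ curves}\label{sec:genus1}

Corollary~\ref{cor:admissible} is not restricted to hyperelliptic curves. In the following case,
the bound does not even depend on the genus.

\begin{theorem}
Let $k$ be a number field of degree at most $d$, let $\pi:C\to A$ be a double cover of a curve of
genus $1$ over $k$, and let $W\in C(k)$ be a ramification point of $\pi$. If
$m\geq24d(\log_2d+17)$, then every point of $C_m(k)$ lies above $W$.
\end{theorem}

\begin{proof}
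We take $\pi(W)$ as the origin of $A$ and write $A:y^2=(x-e_1)(x-e_2)(x-e_3)$. By
Lemma~\ref{lem:basic}(a), there is a pointed morphism $\rho:C_1\to A$ with
$[2]\circ\rho=\pi\circ\pr$. The points of $\rho^{-1}(A[2])$ are those above $W$, and $\rho$ has
ramification index $2$ at each of them. Therefore
$$\tau=\frac{e_1-e_2}{x-e_1}\circ\rho,\qquad\text{for which}\qquad
1+\tau=\frac{x-e_2}{x-e_1}\circ\rho,$$
is admissible. It is defined over $k(e_1,e_2)$, which has degree at most $6d$. We apply
Corollary~\ref{cor:admissible} with $D=24d$.
\end{proof}

\section{Efficiency of iterated two-cover descent}\label{sec:efficiency}

One may ask how soon the uniformity sets in. If we allow a bounded number of further points, and
use Faltings' theorem on subvarieties of abelian varieties, then logarithmically many descents
suffice. We need a lower bound for the gonality of the pull-back $F^{(j)}$ of $F$ under
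multiplication by $2^j$ on $\Jac(F)$, where $F$ is embedded by means of $O$.

\begin{lemma}\label{lem:gonality}
A non-constant function on $F^{(j)}$ over $\CC$ has degree at least $4^j/5$.
\end{lemma}

\begin{proof}
Let $\varphi$ have degree $e$ and let $\Gamma\simeq(\ZZ/2^j\ZZ)^6$ be the group of the cover
$F^{(j)}\to F$. We adjoin the $\Gamma$-conjugates of $\varphi$ to $\CC(\varphi)$ one at a time. We
claim that a field of degree $a$ over $\CC(\varphi)$ arising in this way has genus at most
$(a-1)^2$. Indeed, if the next field has degree $ab$ over $\CC(\varphi)$, then it has the same
degree over the field generated by the new conjugate. Castelnuovo's inequality bounds its genus by
$$b(a-1)^2+(b-1)(ab-1)\leq(ab-1)^2.$$
So the field $M$ generated by all conjugates has genus at most $(e-1)^2$. The group $\Gamma$ acts
on $M$ with a kernel of order at most $e$. If $M$ has genus at least $2$, then Hurwitz's bound
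gives $2^{6j}\leq84e^3$. Otherwise a finite abelian group of automorphisms of $M$ can be generated
by three elements, so $2^{6j}\leq2^{3j}e$. In either case $e\geq4^j/5$.
\end{proof}

\begin{theorem}\label{thm:log}
Let $g\geq2$, $d\geq1$ and $4^{m-3}>640dg^4$. There is a constant $c=c(g,d)$ with the following
property. Let $C:y^2=f(x)$, with $f$ square-free of degree $2g+1$ over a number field $k$ of degree
at most $d$, and mark the point $W$ at infinity. Then at most $c$ points of $C(k)$ have depth at
least $m$. Each such point $P\neq W$ satisfies
$$\mathrm{ht}(x(P))\leq c\,(1+\mathrm{ht}(f)),$$
where $\mathrm{ht}$ is the absolute logarithmic height.
\end{theorem}

\begin{proof}
We may take $m$ as small as the hypothesis allows. Put $D=64dg^4$ and $j=m-3$. By
Lemma~\ref{lem:gonality}, the gonality of $F^{(j)}$ exceeds $2D$. By the theorem of Faltings and
Frey \cite{Faltings,Frey}, such a curve has only finitely many points of degree at most $D$. The
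curve $F_j$ maps to $F^{(j)}$ by Lemma~\ref{lem:basic}(a). So Lemma~\ref{lem:phi} shows that the
values on $C_m(k)$ of the function $\tau$ of Proposition~\ref{prop:tau} lie in a finite set that
depends only on $D$.

If $P\neq W$ lifts to a point where $\tau=t$, then $x(P)$ is a root of the norm, from
$\kbar(u_1,\ldots,u_4)$ to $\kbar(x)$, of
$$(u_1-u_2)(u_4-u_3)-t(u_1+u_4)(u_2+u_3).$$
This norm is a non-zero polynomial in $x$, because $\tau$ is non-constant. Its degree is at most
$16$, and its coefficients are fixed polynomials in $t,\theta_1,\ldots,\theta_4$. Both assertions
follow.
\end{proof}

For curves of genus $2$ over $\QQ$, we may take $m=10$ in Theorem~\ref{thm:log}. We end with some
observations.
\begin{enumerate}
\item Theorem~\ref{thm:log} proves, for the curves $C_m$, the rank-free uniformity predicted in
\cite{CHM}. Unlike the earlier bounds, its constant $c$ is not made effective by the proof.
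\item The genus of $C_m$ grows as an iterated exponential in $m$. Our results describe what descent
can do in principle, and are not meant as a replacement for the algorithm of \cite{BS}.
\item That $W$ is a ramification point is used only to construct $\tau$. For an arbitrary marked
point, the map to $F$ sends it to a point that moves with the curve, and one is led to a problem
resembling the Frey-Mazur conjecture. We do not know the answer to the following.
\end{enumerate}

\begin{question}
Is there an $m=m(g,d)$ such that the map $C(k)\to\Sel_m(C/k)$ is injective for every hyperelliptic
curve $C$ of genus $g\geq2$ over every number field $k$ of degree at most $d$?
\end{question}

\end{document}
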